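\documentclass{amsart}
\usepackage{amssymb}
\theoremstyle{plain}
\newtheorem{Thm}{Theorem}
\newtheorem{Prop}{Proposition}
\newtheorem{Lem}{Lemma}
\numberwithin{equation}{section}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Qb}{\overline{\mathbb{Q}}}
\newcommand{\bx}{\mathbf{x}}
\newcommand{\one}{\mathbf{1}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\vf}{\varphi}
\newcommand{\no}{\medskip\noindent}

\begin{document}
\title[Periods at the speed of the AGM]
{Computing periods at the speed of the arithmetic-geometric mean}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{Primary: 11Y60; Secondary: 33F05, 68W30}

\begin{abstract}
We show that every period can be computed to $N$ bits in time $O(M(N)\log N)$,
the cost of evaluating an elliptic integral by Landen's transformation. The same
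bound holds for the values of any $G$-function at algebraic points and for its
exact $N$-th Taylor coefficient. This saves a factor $\log N$ over binary
splitting.
\end{abstract}

\maketitle

\section{Introduction}

The classical fast method for evaluating an integral goes back to Landen and
Gauss. Replacing $(a,b)$ by $((a+b)/2,\sqrt{ab})$ does not change
\[
\int_0^{\pi/2}\frac{d\theta}{\sqrt{a^2\cos^2\theta+b^2\sin^2\theta}},
\]
and each repetition of this step doubles the number of digits on which $a$ and
$b$ agree. If $M(N)$ is the cost of multiplying $N$-bit integers, then $N$ bits
of the integral are obtained in time
\begin{equation}\label{agm}
O(M(N)\log N).
\end{equation}
This led to the same bound for $\pi$ \cite{Br,Sa}, for the elementary functions
\cite{Br}, and for the numbers $\Gamma(k/24)$ \cite{BZu}; see \cite{BB}.

Transformations of this kind have been sought for other integrals ever since.
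Richelot's transformation treats curves of genus two \cite{BMe}. Boros and Moll
\cite{BM} found one for even rational functions. Hubbard and Moll \cite{HM}
recognized it as the direct image under $z\mapsto(z^2-1)/2z$ and proved that its
iterates converge quadratically. Each of these constructions uses a special
symmetry of the integrand. Behind them lies a general question: which integrals
can be evaluated in time \eqref{agm}?

The natural class to consider is that of \emph{periods} \cite{KZ}. These are the
complex numbers whose real and imaginary parts are absolutely convergent
integrals of rational functions over semialgebraic sets, in any dimension, with
all data defined over $\Q$. Allowing algebraic integrands and coefficients gives
the same class. Periods are reached through Siegel's \emph{$G$-functions}. A
series $f=\sum f_jz^j\in\Qb[[z]]$ is a $G$-function if it satisfies a linear
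differential equation over $\Qb(z)$, and if the conjugates of $f_j$ and the
common denominator of $f_0,\dots,f_j$ grow at most exponentially.

The general method for such series is binary splitting. The coefficients satisfy
a linear recurrence, and the $N$ matrices of the recurrence are multiplied along
a balanced tree. This gives the following result \cite{CC,vdH}.

\begin{Thm}\label{old}
Let $f\in\Qb[[z]]$ satisfy a linear differential equation over $\Qb(z)$. Then
$f_N$ can be computed in time $O(M(N\log N)\log N)$. So can $N$ bits of
$f(\alpha)$, for a fixed algebraic $\alpha$ inside the disc of convergence.
\end{Thm}

For fast multiplication this is $O(M(N)\log^2N)$. The method is applied to
periods in \cite{LMS}. To our knowledge it gives the best published bound even
for $\zeta(3)$ and Catalan's constant. The partial sums of the series for these
constants reduce to fractions of $O(N)$ bits. However, the cancellation occurs
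only near the root of the tree, and the algorithms that exploit it save space
without lowering the order of the running time \cite{CGKZ,CHTZZ}.

Our aim is to remove the extra logarithm for all $G$-functions.

\begin{Thm}\label{coef}
Let $f$ be a $G$-function. Then $f_N$ can be computed exactly in time
$O(M(N)\log N)$.
\end{Thm}

\begin{Thm}\label{val}
Let $\varpi$ be a period, or a finite value at an algebraic point of any analytic
continuation of a $G$-function. Then $\varpi$ can be computed to within $2^{-N}$
in time $O(M(N)\log N)$.
\end{Thm}

Here $f$ and $\varpi$ are fixed, and time means steps of a deterministic
multitape Turing machine. The function $M$ is any bound for multiplication such
that $M(n)/n$ is nondecreasing and $M(kn)\le k^2M(n)$ for $k\ge1$. The choice
$M(n)=O(n\log n)$ of \cite{HvdH} gives $O(N\log^2N)$, and the smaller bound
announced in \cite{OAI} is also admissible. We use freely that division costs
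$O(M(n))$, that gcds and continued fractions cost $O(M(n)\log n)$ \cite{BZ}, and
that merge sorting $n$ records costs $O(\log n)$ per bit.

The proof does not produce a Landen transformation. It recovers a product of
$\ell$ consecutive matrices of the recurrence from its polar parts at large
primes and a real approximation to $O(\ell)$ bits. Modulo a prime $p$, a piece of
the product can be translated by multiples of $p$. We use this freedom to express
all the polar parts through a sparse family of shorter products, whose total
length decreases geometrically from one scale to the next (Sections 2 and 3).
The real approximation comes from factorial series attached to the singularities
of the differential equation, and these series are summed by the same recursion
(Sections 4 to 6).

Several ingredients are borrowed. Working prime by prime is familiar from the
computation of $N!$ \cite{Bo} and of isolated digits of $\pi$ \cite{Be}, and
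rational reconstruction of partial sums appears in \cite{CGKZ}. We use the
accumulating remainder tree of \cite{CGH}, with a formal variable standing for a
multiple of $p$ as in \cite{Ha}; hypergeometric products are cut at their poles
modulo $p$ in \cite{CKR}. Splitting an integer by alternate digits is the device
of Moser and de Bruijn \cite{dB}. The solution of difference equations by
factorial series is classical \cite{No}.

\section{The denominators of a matrix product}

Fix a positive integer $D$ and put $\Lambda=D^{-1}\Z$. A \emph{system} is a
square matrix $R$ of rational functions of $\bx=(x_1,\dots,x_n)$ such that
\[
R=P/q,\qquad R^{-1}=P^*/q.
\]
Here $q$ is a nonzero integer times a product of $d\ge1$ factors $Dx_i+j$ with
$j\in\Z$, and the entries of $P,P^*$ are integer polynomials of total degree at
most $d$. With $\one=(1,\dots,1)$, set
\[
V(\bx,\ell)=R(\bx+(\ell-1)\one)\cdots R(\bx+\one)R(\bx).
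\]

The \emph{$e$-jet} of a function at a point is its Taylor expansion in total
degree less than $e$. We store rational jets over their least common
denominator. A sequence $F_\ell(\bx)$ of matrices of rational functions is
\emph{tame} if there are a constant $C$ and positive integers
$\Delta_1\mid\Delta_2\mid\cdots$, with $\Delta_\ell\le C^\ell$, such that
\begin{equation}\label{tame}
|\Delta_\ell\,w|_p\le(|\bx|+\ell+1)^{Ce}.
\end{equation}
This is required for all primes $p$, all $e\ge1$, all $\bx\in\Lambda^n$ with
$q(\bx+k\one)\ne0$ for $0\le k<\ell$, and all coefficients $w$ of the $e$-jet of
$F_\ell$ at $\bx$. Sums and products of two tame sequences are tame. By the
ultrametric inequality, so are $\sum_{k\le\ell}F_k(\bx)$ and
$\sum_{k\le\ell}F_k(\bx+(\ell-k)\one)$. The system is called tame if
$V(\bx,\ell)$ and $V(\bx,\ell)^{-1}$ are tame.

\begin{Lem}\label{poch}
Let $(x)_\ell=x(x+1)\cdots(x+\ell-1)$. The function $(x)_\ell/\ell!$ and its
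reciprocal satisfy \eqref{tame}, with $\Delta_\ell=D^{2\ell}$, at every
$x\in\Lambda$ where $(x)_\ell\neq0$.
\end{Lem}

\begin{proof}
Put $Z=D(|x|+\ell)$. If $x\in\Z_p$, the numbers of multiples of $p^i$ among the
factors of $(x)_\ell$ and of $\ell!$ differ by at most one, and both vanish for
$p^i>Z$. So the quotient and its reciprocal have $p$-adic absolute value at most
$Z$. If $x\notin\Z_p$, then $p\mid D$ and the valuation of the quotient lies
between $-v_p(D^{2\ell})$ and $0$. For the higher coefficients use
$(x+\eta)_\ell=(x)_\ell\prod_k(1+\eta/(x+k))$ and $|1/(x+k)|_p\le Z$.
\end{proof}

We shall work on a line $\bx_0+y\one$, with $\bx_0\in\Lambda^n$ and
$y\in\Lambda$, and write $R(y)$ and $q(y)$. Jets are still taken in all $n$
variables. Up to a fixed integer factor, $q(y)$ is a product of $d$ integers
$D(y-\sigma)$, and these $\sigma\in\Lambda$ are the \emph{singular points}. The
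interval $I=[y,y+\ell)$ is the set $\{y,y+1,\dots,y+\ell-1\}$; its \emph{ends}
are $y$ and $y+\ell$. It is \emph{regular} if it contains no singular point, and
then we put
\[
V(I)=V(\bx_0+y\one,\ell),\qquad Q(I)=\prod_{k\in I}q(k).
\]

From now on $N$ is large, and the points, lengths and orders of jets satisfy
\begin{equation}\label{range}
|\bx_0|+|y|=O(N),\qquad 1\le N/\ell\le(\log N)^{O(1)},\qquad e\le(\log N)^{O(1)}.
\end{equation}
We write $\lambda(\ell)=1+\log(N/\ell)$. The constants implied in \eqref{range}
affect other implied constants and how large $N$ must be. They do not affect the
constants $C_0,C_1,\kappa,c,B,\delta$ introduced below.

\begin{Lem}\label{size}
Let $R$ be tame, let $I$ be regular of length $\ell$, and let
$\lambda=\lambda(\ell)$.

(a) The integer $Q(I)$ has $O(\ell\lambda/\log N)$ distinct prime factors.

(b) The numerators and the denominators of the $e$-jets of $V(I)^{\pm1}$ have
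$O(e\ell\lambda)$ bits.

(c) The part of each denominator composed of primes $p\le\ell/e$ is at most
$2^{C_0\ell}$, where $C_0$ depends only on the system and on $D$.
\end{Lem}

\begin{proof}
For fixed $\sigma$, the numbers $D(k-\sigma)$ with $k\in I$ are nonzero integers
of size $O(N)$ in a progression of difference $D$. Their product is divisible by
the part of $\ell!$ prime to $D$, which is at least $\ell!/D^\ell$. So its prime
factors above $\ell$ have product $\exp O(\ell\lambda)$. There are
$O(\ell/\log N)$ primes up to $\ell$, and (a) follows.

Only primes dividing $Q(I)$ occur in a denominator. By \eqref{tame}, each of them
contributes at most $N^{2Ce}$ beyond its share of $\Delta_\ell$. This bounds the
denominators in (b). It also gives (c), since there are at most
$4\ell/(e\log N)$ primes up to $\ell/e$.

On the complex polydisc of radius $1/(2D)$ about our point, every linear factor
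of $q$ keeps at least half its absolute value, and $P,P^*$ are $O(N^d)$. A
product of $\ell$ distinct nonzero integers has absolute value at least
$\ell!/2^\ell$. Hence $\|V^{\pm1}\|\le\exp O(\ell\lambda)$ on the polydisc, and
Cauchy's estimates bound the numerators.
\end{proof}

Put $C_1=2C_0+2$. Call $p$ \emph{large} if $p>\ell/e$. The \emph{polar part} of a
rational number at $p$ is its class modulo $\Z_p$.

\begin{Lem}\label{recon}
The $e$-jet of $V(I)$, or of $V(I)^{-1}$, can be recovered from its polar parts
at the large primes and an approximation to within $2^{-C_1\ell}$. The time
required is $O((e\lambda)^{c}M(\ell)\log N)$, where $c$ depends only on $n$.
\end{Lem}

\begin{proof}
For each coefficient, represent the polar parts by fractions in $[0,1)$ with
prime power denominators. The nonzero ones have $O(e\ell\lambda)$ bits in all,
and we add them along a binary tree. The coefficient minus this sum has
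denominator at most $2^{C_0\ell}$, so it is found from the approximation by
continued fractions.
\end{proof}

\section{A recursion on blocks}

Let $R$ be a tame system. We want the $e$-jet of $V(I_*)$, where $I_*$ is a
regular interval of length $L$ satisfying \eqref{range}.

We are given two constants, an integer $K\ge1$ and an exponent $c_0$; their roles
appear in Proposition \ref{main}. The letter $c$ denotes a sufficiently large
integer, depending only on $n$ and $c_0$. It absorbs the cost of arithmetic on
jets, which have at most $e^n$ coefficients. Put
\[
\kappa=d+2,\qquad B=9\kappa^{4c},\qquad H=(K+1)B.
\]
Let $\ell_0$ be the largest power of $B$ not exceeding $L$, and put
\[
\ell_t=B^{-t}\ell_0,\qquad e_t=\kappa^te,\qquad\lambda_t=\lambda(\ell_t).
\]
Let $T$ be the least integer with $B^{T/4}\ge\log^3N$. Then $\ell_t$ and $e_t$
satisfy \eqref{range} for $0\le t\le T+1$.

The set $\cA$ of \emph{anchors} consists of the ends of $I_*$ and the points
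$\sigma$ and $\sigma+1$, for all singular $\sigma$. Define $X_{-2}=X_{-1}=\cA$
and, for $t\ge0$,
\begin{equation}\label{X}
X_t=\bigl(X_{t-2}+\ell_t\{-B,\dots,B\}\bigr)\cup
\{y\in\cA+\ell_t\Z:\operatorname{dist}(y,\cA)\le H\ell_t\}.
\end{equation}
Then $\cA\subset X_t\subset\cA+\ell_t\Z$, and every point of $X_t$ is within
$2HL$ of an anchor. Since $|X_t|\le(2B+1)|X_{t-2}|+O(1)$, we have
\begin{equation}\label{count}
|X_t|=O((3B)^{t/2}),\qquad\kappa^{ct}|X_t|=O(B^{3t/4}).
\end{equation}

For $0\le t\le T+1$, a \emph{block of level $t$} is a regular interval $I$ of
length $\ell_t$ with both ends in $X_t$. Its \emph{jet} is the $e_t$-jet of
$V(I)$. It is \emph{far} if its distance from every singular point is at least
$K\ell_t$, and \emph{near} otherwise. A subdivision of $I_*$ would contain about
$B^t$ intervals of length $\ell_t$, so by \eqref{count} the blocks are sparse.

Nevertheless, blocks suffice to make up any length, down to the scale $\ell_T$,
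if we work from two ends. Let $t\ge-1$ and $0\le k<\ell_t$. Write
$k=\sum_{\tau>t}d_\tau\ell_\tau$ in base $B$, and put
\begin{equation}\label{split}
k'=\sum_{\substack{t<\tau\le T\\ \tau\equiv t\ (\mathrm{mod}\ 2)}}d_\tau\ell_\tau,
\qquad k''=k-k'.
\end{equation}
Start at a point of $X_t$ and walk the distance $k'$ in either direction, taking
$d_{t+2}$ steps of length $\ell_{t+2}$, then $d_{t+4}$ steps of length
$\ell_{t+4}$, and so on. By \eqref{X}, each step of length $\ell_\tau$ has both
ends in $X_\tau$. The same holds for a walk of length $k''$ from an anchor, as
long as $\tau\le T$. What remains of this second walk is shorter than $\ell_T$.

The next lemma reads certain stretches of a table of primes, stored as an array
of bits. We assume for now that these are supplied in the order of use. Their
preparation is counted in Section 6.

\begin{Lem}\label{polar}
Let $I$ be a block of level $t<T$. Given the jets of the blocks of levels greater
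than $t$, the polar parts of the $e_t$-jets of $V(I)^{\pm1}$ at all primes
$p>\ell_t/e_t$ can be found in time
\begin{equation}\label{cost}
O\bigl((e_t\lambda_t)^cM(\ell_t)\log N+
e_t^c\,B^{(T-t)/2}M(\ell_T\log N)\log N\bigr).
\end{equation}
\end{Lem}

\begin{proof}
\emph{The primes.} Call $k\in I$ \emph{bad} for $p$ if $p\mid q(k)$. Only primes
with a bad point matter. For such a pair we have $D(k-\sigma)=jp$ with $\sigma$
singular and $0<|j|=O(Ne_t/\ell_t)$. For given $\sigma$ and $j$, the prime $p$
lies in a range of length $O(\ell_t/|j|)$. We scan these stretches of the table,
of total length $O(\ell_t(\lambda_t+\log e_t))$, at a cost of $O(\log N)$ per
bit. Then we sort the pairs $(p,k)$ by $p$.

\emph{The precision.} Fix $p$. By \eqref{range}, $p^2$ exceeds every
$|D(k-\sigma)|$, and each $\sigma$ accounts for at most $e_t$ bad points. Let
$\eta$ be the vector of jet variables. The product of the expansions of $q(k)$
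over the bad $k$ is a unit of $\Z_p[[\eta]]$ times at most $de_t$ factors
$jp+D\eta_i$ with $p\nmid j$. So the $e_t$-jet of its reciprocal has coefficients
in $p^{-E}\Z_p$, where $E=(d+1)e_t$.

Removing the bad points cuts $I$ into at most $de_t+1$ segments $J$. The Taylor
series of each $V(J)$ is invertible over $\Z_p[[\eta]]$. The $e_t$-jets of the
$V(J)$ modulo $p^E$, together with the bad factors, therefore determine the polar
parts of both $V(I)$ and $V(I)^{-1}$.

\emph{The translation.} Let $J=[y,y+k)$ be a segment, so that $k<\ell_t$. Either
$y$ is an end of $I$, or $y\equiv\sigma+1$ modulo $p\Lambda$ for some singular
$\sigma$. Likewise $y+k$ is an end of $I$ or is congruent to some $\sigma$. Since
$J\ne I$, we obtain
\[
y\equiv u,\qquad y+k\equiv v\pmod{p\Lambda},
\]
where one of $u,v$ is an anchor and the other lies in $X_t$. Split $k$ by
\eqref{split}, and assign $k''$ to the anchor and $k'$ to the other point. Denote
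the lengths assigned to $u$ and $v$ by $k_u$ and $k_v$. Then $J$ is the
concatenation of translates, by elements of $p\Lambda$, of
\begin{equation}\label{req}
[u,u+k_u)\quad\text{and}\quad[v-k_v,v).
\end{equation}
In particular $q$ is prime to $p$ on these intervals. So they are regular, and
the products over all their subintervals have $p$-integral Taylor series.

Translation by $h\in p\Lambda$ acts on such a series by $\eta\mapsto\eta+h\one$.
The result in degree less than $e_t$, modulo $p^E$, depends only on the terms of
degree less than $e_t+E=e_{t+1}$. It is thus enough to find the $e_{t+1}$-jets of
the products over the intervals \eqref{req}, modulo $p^E$. Call such an interval,
together with its prime, a \emph{request}. By Lemma \ref{size}(a) there are
$O(e_t\ell_t\lambda_t/\log N)$ requests. Once they are answered, the remaining
work is $O(e_t^{O(1)}\log^2N)$ per request by schoolbook arithmetic, which is
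within \eqref{cost}.

\emph{The trees.} Group the requests by starting point, by direction, and by
whether the length is of type $k'$ or $k''$. There are $O(1)$ groups. The walks
of a group form a tree, in which an edge of level $\tau$ is the choice of the
digit $d_\tau$. Label the edge with a numerator and a denominator for the
$e_{t+1}$-jet of the product over its $d_\tau$ steps.

For $\tau\le T$ only alternate digits occur, so there are $O(B^{(\tau-t)/2})$
edges of level $\tau$. Their steps are blocks, whose jets are given. The total
cost of these labels is
\[
O\Bigl(\sum_{t<\tau\le T}B^{(\tau-t)/2}(e_\tau\lambda_\tau)^cM(\ell_\tau)\Bigr)
=O((e_t\lambda_t)^cM(\ell_t)),
\]
because $\kappa^c\le B^{1/4}$ and $M(\ell_\tau)\le B^{t-\tau}M(\ell_t)$. The
steps with $\tau>T$ lie in $O(B^{(T-t)/2})$ intervals of length $\ell_T$. On each
of these we build the full $B$-ary product trees of the jets of $P$ and of $q$,
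without cancellation. This gives the remaining labels, at the cost of the second
term of \eqref{cost}. In both cases the denominator of a label is invertible
modulo the prime of any request that uses the edge.

Below each leaf attach a balanced binary tree, with trivial labels, whose leaves
are the requests ending there. The depth is still $O(\log N)$. Going up, give
each node a modulus, the product of $p^E$ over the requests below it. The moduli
at one depth have $O(e_t^2\ell_t\lambda_t)$ bits in all. Going down, compute at
each node the ordered product of the labels from the root, reduced by the modulus
of the node. Numerators and denominators are kept separately. The work at an edge
is $O(e_t^{O(1)})$ multiplications and divisions of integers of the size of its
label or of the parent's modulus. Summing over the edges gives \eqref{cost}. At
the leaves we divide by the denominators, which answers the requests.
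\end{proof}

\begin{Prop}\label{main}
Suppose that for each far block $I$ of level $t<T$, the $e_t$-jet of one of
$V(I)$, $V(I)^{-1}$ can be approximated to within $2^{-C_1\ell_t}$ in time
$O((e_t\lambda_t)^{c_0}M(\ell_t)\log N)$. The approximation may use the jets of
the blocks of level $t+2$ with which $I$ begins and ends. Then the $e$-jet of
$V(I_*)$ can be computed exactly in time $O((e\lambda(L))^cM(L)\log N)$.
\end{Prop}

\begin{proof}
We compute the jets of all blocks, the shortest first. Levels $T+1$ and $T$ are
done by binary splitting, in time $O(e_T^cM(\ell_T\log N)\log N)$ per block. Let
$t<T$. By the choice of $H$, a near block of level $t$ is the concatenation of
$B$ blocks of level $t+1$, and we multiply their jets. For a far block we use the
hypothesis with Lemmas \ref{polar} and \ref{recon}, and invert the jet if
necessary. In both cases the cost is at most \eqref{cost}.

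By \eqref{count}, the first terms of \eqref{cost} add up to a constant times
\[
(e\lambda(L))^cM(L)\log N\;\sum_{t\ge0}(t+1)^cB^{-t/4},
\]
and the series converges. At any one level, the second terms add up to a constant
times
\[
e^cB^{3T/4}M(\ell_T\log N)\log N\le e^cB^{-T/4}M(L)\log^3N\le e^cM(L).
\]
The same estimate covers levels $T$ and $T+1$, and there are $O(\log N)$ levels.
On a Turing machine, the stored jets needed at level $t$ are copied and delivered
to all the blocks of that level at once, by sorting. This costs $O(\log N)$ per
bit stored or copied, and is dominated by the same convergent series.

Finally $L<\ell_{-1}$, and both ends of $I_*$ are anchors. So \eqref{split}, with
$t=-1$, writes $I_*$ as a concatenation of fewer than $B$ blocks of each level
$0,\dots,T$ and one interval shorter than $\ell_T$. We treat the latter by binary
splitting, multiply the $O(T)$ jets, and reduce once to lowest terms.
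\end{proof}

\section{The recurrence of a $G$-function}

The coefficients of a $G$-function lie in a number field. Their coordinates in a
basis over $\Q$ are linear combinations of their conjugates, so these coordinates
again define $G$-functions. Polynomials are trivial for our purposes. We
therefore let $f\in\Q[[z]]$ be a $G$-function that is not a polynomial, and let
$\cL$ be an operator of minimal order $\mu$ annihilating it.

We use the theorem of Andr\'e, Chudnovsky and Katz; see \cite[p.~719]{An} and
\cite[\S4.1]{FR}. It states that \emph{$\cL$ is Fuchsian with rational exponents,
and that at each $\xi\in\Qb$ it has a basis of solutions
$(F_1(u),\dots,F_\mu(u))\,u^\Theta$, where $u=z-\xi$, the $F_i$ are
$G$-functions, and $\Theta$ is a matrix over $\Qb$ with rational eigenvalues.}

With $\theta=z\,d/dz$, normalize
\[
\cL=\sum_{i=0}^rz^ia_i(\theta)=\omega(z)\theta^\mu+\cdots,\qquad
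a_i\in\Z[x],\quad a_0a_r\ne0.
\]
Here $r\ge1$. Since $0$ and $\infty$ are at worst regular singular points with
rational exponents, $a_0$ and $a_r$ have degree $\mu$ and rational roots. In
particular $\omega(0)\ne0$ and $\deg\omega=r$.

The coefficients satisfy $\sum_ia_i(j-i)f_{j-i}=0$. For large $j$ we write this
as
\[
\mathbf f_j=R_0(j)\,\mathbf f_{j-1},\qquad
\mathbf f_j=(f_j,\dots,f_{j-r+1})^{\mathsf T},
\]
where $R_0(x)$ is a companion matrix of determinant $\pm a_r(x-r)/a_0(x)$. Both
$R_0$ and $R_0^{-1}$ are bounded at infinity. Let $D$ be any common denominator
of the roots of $a_0a_r$. Then $R_0$ is a system in one variable, with
denominator $q_0$ a constant multiple of $x\,a_0(x)a_r(x-r)$. We denote its
products by $V_0(x,\ell)$.

Define $g_\ell\in\Q(x)$ by
\[
\cL\Bigl(\sum_{\ell\ge0}g_\ell(x)z^{x+\ell}\Bigr)=z^x,
\]
and put $g_\ell=0$ for $\ell<0$. Suppose that $\sum_ia_i(x+j-i)w_{j-i}=0$ for all
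$j\ge0$. Applying $\cL$ to $\sum_{j\ge0}w_jz^{x+j}$ gives
\begin{equation}\label{entries}
w_\ell=-\sum_{0\le j<i\le r}a_i(x+j-i)\,g_{\ell-j}(x+j)\,w_{j-i}\qquad(\ell\ge0).
\end{equation}
So for $\ell\ge r$ the entries of $V_0(x,\ell)$ are fixed $\Z[x]$-linear
combinations of the $g_{\ell-i}(x+j)$, with $i$ and $j$ bounded.

To describe $g_\ell$, let $Y=(\theta^{i-1}y_j)$ be the Wronskian matrix of a
basis of solutions. Let $\cK(z,w)$ be the $(1,\mu)$ entry of
$Y(z)Y(w)^{-1}/\omega(w)$, the same branch of $Y$ being used when $w$ is close to
$z$. Square brackets denote the extraction of a coefficient.

\begin{Lem}\label{kernel}
(a) Near $s=1$ we have $\cK(z,sz)=\sum_jk_j(z)(s-1)^j$. The $k_j$ are rational,
bounded at infinity, and have poles only at roots of $\omega$.

(b) Let $\xi$ be $0$ or a root of $\omega$. Put $(u,u')=(z,w)$ in the first case
and $(u,u')=(1-z/\xi,1-w/\xi)$ in the second. Near $\xi$, the kernel $\cK(z,w)$
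is a finite sum of terms
\begin{equation}\label{local}
[\eps^\nu]\ \vf(u)\,\psi(u')\,(u/u')^{\beta+\eps},
\end{equation}
where $\beta\in\Q$, and $\vf=\sum\vf_iu^i$ and $\psi=\sum\psi_iu^i$ are
$G$-functions divided by powers of $u$.
\end{Lem}

\begin{proof}
We have $\theta Y=AY$, where $A$ is bounded at infinity and has poles only at
roots of $\omega$. The matrices $A_j=Y\theta^j(Y^{-1}/\omega)$ satisfy
$A_0=1/\omega$ and $A_{j+1}=\theta A_j-AA_j$, so they have the same two
properties. Taylor's formula in $\log s$ gives (a).

For (b), choose the basis so that $Y=F(u)u^\Theta$, where the entries of $F$ are
$G$-functions divided by powers of $u$. Then
$Y(z)Y(w)^{-1}=F(u)(u/u')^\Theta F(u')^{-1}$. The Wronskian $\det Y$ is a product
of rational powers of linear forms. So $1/\det F$ is an algebraic Laurent series,
and by Eisenstein's theorem it is a $G$-function divided by a power of $u$.
Cramer's rule gives the same for the entries of $F^{-1}$.
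\end{proof}

For $x$ large and positive, variation of constants shows that
$y=z^x\int_0^1\cK(z,sz)s^{x-1}ds$ solves $\cL y=z^x$ near $0$. For irrational $x$
there is only one solution equal to $z^x$ times a Laurent series. Using
\eqref{local} at $\xi=0$, we obtain
\begin{equation}\label{green}
g_\ell(x)=\int_0^1[z^\ell]\cK(z,sz)\,s^{x-1}ds
=\sum_{\text{terms}}\ \sum_k\frac{\vf_{\ell-k}\,\psi_k}{(x+k-\beta)^{\nu+1}},
\end{equation}
where $-O(1)\le k\le\ell+O(1)$. The outer members agree as rational functions.

\begin{Lem}\label{istame}
The system $R_0$ is tame.
\end{Lem}

\begin{proof}
The numerators in \eqref{green}, for all lengths up to $\ell$, have a common
denominator at most $C^\ell$. Extend $|\cdot|_p$ to $\Qb$. If $x\in\Lambda$ and
$x+k-\beta\ne0$, then $|1/(x+k-\beta)|_p=O(|x|+\ell+1)$, uniformly in $p$. So
\eqref{entries} and \eqref{green} give \eqref{tame} for $V_0$, provided that
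$\ell\ge r$ and that $[x,x+\ell)$ avoids a fixed neighborhood of $0$. Any regular
interval is made of at most two such intervals and $O(1)$ single points, and a
single factor $R_0(k)$ clearly satisfies \eqref{tame}. Thus $V_0$ is tame.

Next, $1/\det V_0$ is the $\ell$-th power of a rational constant times $\mu$
quotients $(x-\alpha)_\ell/(x-\alpha')_\ell$, where $\alpha,\alpha'$ are roots of
$q_0$. It is tame by Lemma \ref{poch}. Hence $V_0^{-1}$ is tame by Cramer's rule.
\end{proof}

\section{A particular factorial series}

We first apply Proposition \ref{main} to series whose terms decrease so quickly
that the approximations can be obtained by truncation.

\begin{Lem}\label{fact}
Fix a $G$-function $\sum f_jz^j$ and positive integers $D$ and $j_0$. There are
constants $\delta>0$ and $c$ with the following property. Let $a,b\in D^{-1}\Z$
be $O(N)$, let the length $m$ and the order $e$ satisfy \eqref{range}, and suppose
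that
\[
|a|+m\le\delta|b|,\qquad a+j\ne0\quad(j_0\le j<m).
\]
Then the $e$-jet in $(a,b)$ of
\begin{equation}\label{series}
\sum_{j=0}^mf_j\,\frac{(a)_j}{(b)_j}
\end{equation}
can be computed exactly in time $O((e\lambda(m))^cM(m)\log N)$. Its coefficients
have $O(em\lambda(m))$ bits.
\end{Lem}

\begin{proof}
We may take $f$ as in Section 4, replace $D$ by a multiple, and increase $j_0$
beyond the roots of $q_0$. Put $\rho=x_2/x_3$ and consider the system
\[
R(x_1,x_2,x_3)=\begin{pmatrix}\rho R_0(x_1)&0\\1&1\end{pmatrix},
\qquad q=D^2x_2x_3\,q_0(x_1),
\]
where $1$ is the identity matrix of order $r$. On an interval of length $\ell$,
let $U_k$ be the product of the first $k$ factors $\rho R_0$, and let $U_k^*$ be
the inverse of the product of the last $k$. Then
\begin{equation}\label{VU}
V=\begin{pmatrix}U_\ell&0\\ \sum_{k=0}^{\ell-1}U_k&1\end{pmatrix},\qquad
V^{-1}=\begin{pmatrix}U^*_\ell&0\\ -\sum_{k=1}^{\ell}U^*_k&1\end{pmatrix}.
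\end{equation}
Since $U_k=V_0(x_1,k)\,(x_2)_k/(x_3)_k$, Lemmas \ref{poch} and \ref{istame} show
that $R$ is tame.

Take $\bx_0=(1,a,b)$ and the regular interval $I_*=[j_0,m)$. Apply $V(I_*)$ to
the vector with components $\mathbf f_{j_0}(a)_{j_0}/(b)_{j_0}$ and $0$. The two
components of the result add up to $\sum_{j=j_0}^m\mathbf f_j(a)_j/(b)_j$. So the
bound on the size follows from Lemma \ref{size}, and it remains to verify the
hypothesis of Proposition \ref{main}. We take $K=1$. The approximations will need
only the inversion of a jet and some divisions, so $c_0$ is an absolute constant.
Thus $C_1$, $B$ and $H$ are fixed before $\delta$.

The singular points are $-a$, $-b$ and some bounded points, among them $y=-1$. On
a far block $|x_1|$ is therefore large, and $R_0^{\pm1}$ is bounded by a constant
depending only on $f$. Every block lies within $3Hm$ of an anchor. Hence one of
the inequalities
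\[
|y|\le5H\delta|b|,\qquad|y+b|\le5H\delta|b|
\]
holds throughout the block. Now $\rho=(a+y)/(b+y)$. For small $\delta$, on a far
block we get $\|\rho R_0\|\le CH\delta$ in the first case and
$\|(\rho R_0)^{-1}\|\le CH\delta$ in the second. These bounds persist on complex
polydiscs of radius $1$.

Let $I$ be a far block of level $t$. In the first case let $I'$ be its initial
block of level $t+2$. By \eqref{VU},
\[
\|V(I)-V(I')\|=O\bigl((CH\delta)^{\ell_t/B^2}\bigr)
\]
on the polydisc, and by Cauchy's estimates the same holds for the coefficients of
the jets. In the second case this bound holds for $V(I)^{-1}-V(I')^{-1}$, where
$I'$ is the final block of level $t+2$. If
$CH\delta\le2^{-(C_1+1)B^2}$, these are approximations of the required accuracy.
\end{proof}

\no
{\bf Note.} The blocks around $y=-b$ are nowhere near the range of summation.
They occur because the summands have poles modulo the primes dividing $b+j$. The
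terms grow rapidly on these blocks, which is why the inverse products were
carried along.

\section{The computation of $f_N$}

We return to $R_0$, whose products need not contract. On a far block we shall
approximate $g_\ell(x)$ by a bounded number of series \eqref{series}.

Let $\ell$ be large and $m=\lfloor\ell/3\rfloor$. In every term \eqref{local}
attached to a root $\xi$ of $\omega$, truncate $\vf$ and $\psi$ after degree $m$.
Let $\widetilde\cK(z,w)$ be the sum of the truncated terms over all these $\xi$.
It is holomorphic near $z=w=0$, and we put
\[
\tilde g_\ell(x)=\int_0^1[z^\ell]\widetilde\cK(z,sz)\,s^{x-1}ds
=\sum_{k=0}^\ell\frac{[z^{\ell-k}w^k]\,\widetilde\cK(z,w)}{x+k}.
\]

\begin{Lem}\label{approx}
There is a constant $C$, depending only on $f$, such that for all complex $x$
with $|x|\ge2\ell$,
\[
|g_\ell(x)-\tilde g_\ell(x)|\le C^\ell\,(2\ell/|x|)^{\ell/4}.
\]
\end{Lem}

\begin{proof}
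Write $\gamma=\beta+\eps$. If $w=sz$, then $u'=u+(s-1)(u-1)$, so that
\[
[(s-1)^j]\ u^iu'^{\,i'}(u/u')^\gamma=\binom{i'-\gamma}{j}(u-1)^j\,u^{i+i'-j}.
\]
This is a rational function of $z$. It has no finite pole other than $\xi$, and
it is $O(z^{i+i'})$ at infinity. The terms omitted in the truncation have
$i+i'\ge m-O(1)$, so for $j\le\ell/4$ they contribute no pole at $\xi$. By Lemma
\ref{kernel}, for these $j$ the coefficient of $(s-1)^j$ in
$(\cK-\widetilde\cK)(z,sz)$ is a polynomial in $z$ of degree at most $2m<\ell$.

Consequently $[z^\ell](\cK-\widetilde\cK)(z,sz)$ vanishes to order at least
$\ell/4$ at $s=1$. It grows at most like a power of $1/s$ at $s=0$. Letting
$x\to+\infty$ in the integrals, we see that the rational function
$g_\ell-\tilde g_\ell$ vanishes to order at least $\ell/4$ at infinity.

Its poles lie in $|x|\le\ell+O(1)$. On $|x|=2\ell$ we have $|g_\ell|\le C^\ell$
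by \eqref{green}. The same is true of $\tilde g_\ell$, because
$|\widetilde\cK|\le C^m$ on a fixed bidisc about the origin. The maximum
principle in $|x|\ge2\ell$ finishes the proof.
\end{proof}

Next we show that $\tilde g_\ell$ factors. For negative $i$, the symbol $(a)_i$
means $\Gamma(a+i)/\Gamma(a)$.

\begin{Lem}\label{closed}
With $\gamma=\beta+\eps$, the contribution of a term \eqref{local} to
$\tilde g_\ell(x)$ is
\[
\xi^{-\ell}\,[\eps^\nu]\Bigl(\frac{-\gamma}{x(x+\ell)}\,S_0S_1S_2-S_3\Bigr),
\]
where
\begin{gather*}
S_0=\sum_{j=0}^{\ell-1}\frac{(\gamma)_j}{j!}\,\frac{(1-\ell)_j}{(x+1)_j},\\
S_1=\sum_{i\le m}\vf_i\,\frac{(1+\gamma)_i}{(1+\gamma-x-\ell)_i},\qquad
S_2=\sum_{i\le m}\psi_{i}\,\frac{(1-\gamma)_{i}}{(1-\gamma+x)_{i}},
\end{gather*}
and $S_3$ is a fixed polynomial in $x$ and $\ell$ with coefficients in
$\Qb(\gamma)$.
\end{Lem}

\begin{proof}
Rescaling $z$ gives the factor $\xi^{-\ell}$ and reduces us to $u=1-z$. We prove
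an identity of rational functions in $x$ and $\gamma$, so we may assume that $x$
is a positive integer and $\gamma\notin\Z$. The coefficient of $\vf_i\psi_{i'}$
is then
\begin{multline*}
[z^{x+\ell}]\ u^{i+\gamma}\int_0^zw^{x-1}(1-w)^{i'-\gamma}dw\\
=[z^{x+\ell}]\Bigl(\frac{(x-1)!}{(i'+1-\gamma)_x}\,u^{i+\gamma}
-\sum_{j=0}^{x-1}\binom{x-1}{j}\frac{(-1)^j\,u^{i+i'+1+j}}{i'+1+j-\gamma}\Bigr).
\end{multline*}
The exponents in the last sum are integers less than $x+\ell$, so only the
negative ones contribute. They occur for a fixed finite set of triples
$(i,i',j)$. Since $[z^{x+\ell}]u^{-k}=\binom{x+\ell+k-1}{k-1}$, they make up
$S_3$. The first term contributes
\[
\frac{(x-1)!\,(-i-\gamma)_{x+\ell}}{(i'+1-\gamma)_x\,(x+\ell)!}
=\frac{-\gamma}{x(x+\ell)}\cdot\frac{(x+1-\gamma)_{\ell-1}}{(x+1)_{\ell-1}}\cdot
\frac{(1+\gamma)_i}{(1+\gamma-x-\ell)_i}\cdot
\frac{(1-\gamma)_{i'}}{(1-\gamma+x)_{i'}}.
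\]
The second factor on the right is $S_0$, by the Chu--Vandermonde identity.
\end{proof}

We can now prove the principal theorem.

\begin{proof}[Proof of Theorem \ref{coef}]
Take $f$ as in Section 4, and a positive integer $j_0$ beyond the roots of $q_0$.
Then $\mathbf f_N=V_0(I_*)\mathbf f_{j_0}$, where $I_*=[j_0+1,N+1)$. We apply
Proposition \ref{main} to $R_0$, with $\bx_0=0$ and $e=1$.

Let $I$ be a far block of level $t$. By \eqref{entries}, it suffices to find the
$e_t$-jets of a bounded number of functions $g_\ell$ at points $x\in\Lambda$, to
within $2^{-(C_1+1)\ell_t}$. Here $\ell=\ell_t-O(1)$. Since $0$ is a singular
point, $|x|\ge K\ell_t-O(1)$. Apply Lemma \ref{approx} and Cauchy's estimates on
the unit disc about $x$. If the constant $K$ is large enough, replacing $g_\ell$
by $\tilde g_\ell$ uses at most half of the permitted error.

Now use Lemma \ref{closed}. Apart from boundedly many terms of negative index,
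$S_1$ and $S_2$ are series \eqref{series}, expanded about
\[
(a,b)=(1+\beta,\,1+\beta-x-\ell)\quad\text{and}\quad(a,b)=(1-\beta,\,1-\beta+x).
\]
Each coefficient $[\eps^k]S_0$ is also such a series, with $(a,b)=(1-\ell,x+1)$,
upper limit $\ell-1$, and $G$-function $(1-z)^{-\beta}(-\log(1-z))^k/k!$. The
terms of negative index and $S_3$ have poles of bounded order at $\eps=0$, and we
expand them directly. So only boundedly many powers of $\eps$ are needed, and
only finitely many $G$-functions occur.

For $K$ large enough, all these series satisfy the hypotheses of Lemma
\ref{fact}. That lemma computes their jets of order $e_t+O(1)$. A linear
substitution turns these into jets in $(x,\eps)$. We combine them in a fixed
number field and evaluate the result numerically. The time is
$O((e_t\lambda_t)^{c_0}M(\ell_t)\log N)$, where $c_0$ and $K$ depend only on $f$.
Proposition \ref{main} now gives $V_0(I_*)$ in time $O(M(N)\log N)$.

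It remains to supply the stretches of the table of primes. The list of all
blocks, including those inside the calls to Lemma \ref{fact}, depends only on
$N$. It has $(\log N)^{O(1)}$ members, and so does the list of stretches; both
can be written down in advance. The primes up to $O(N)$ can be tabulated on a
multitape Turing machine in time $O(N\log N)$ \cite{Se}. We copy the stretches
from this table in order of position, and then sort them into order of use. This
costs a further $O(\log N)$ per bit copied, as much as was already allowed for
scanning them.
\end{proof}

\section{Evaluation of the integrals}

\begin{proof}[Proof of Theorem \ref{val}]
Let $\varpi$ be a finite value at an algebraic point of an analytic continuation
of a $G$-function. Fischler and Rivoal \cite[Theorem 1]{FR} proved that its real
and imaginary parts are each of the form $f(1)$, where $f\in\Q[[z]]$ is a
$G$-function with radius of convergence greater than $2$. The $N$-th coefficient
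of the $G$-function $f(z)/(1-z)$ is $f(1)+o(2^{-N})$. So Theorem \ref{coef} and
one division give the result.

The passage from periods to $G$-functions is known; Andr\'e \cite{An2} attributes
it to Fres\'an. By Ayoub's presentation of the ring of periods \cite{Ay}, every
period is of the form $(2\pi i)^{-k}\int_{[0,1]^n}F$, where $F=\sum F_\alpha
\bx^\alpha$ is algebraic over $\Q(x_1,\dots,x_n)$ and converges on a polydisc of
radius greater than $1$. The integral is the value at $1$ of
\[
f(z)=\sum_\alpha\frac{F_\alpha\,z^{|\alpha|}}{(\alpha_1+1)\cdots(\alpha_n+1)},
\]
whose radius of convergence exceeds $1$. This series is obtained from an
algebraic one by a Hadamard product and the substitution $x_i=z$, so it satisfies
a linear differential equation \cite{Li}. The conjugates of $F$ are algebraic,
hence convergent near $0$. Eisenstein's theorem and the bound
$\operatorname{lcm}(1,\dots,j)\le3^j$ control the denominators. Thus $f$ is a
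$G$-function, and the first part applies to $f(1)$ and to $\pi=4\arctan1$.
\end{proof}

\no
{\bf Example 1.} The bound \eqref{agm} holds for every convergent abelian
integral with algebraic data, complete or incomplete, on a curve of any genus. It
also holds for the volume of every bounded semialgebraic set defined over $\Q$.

\no
{\bf Example 2.} Ap\'ery's constant and Catalan's constant are the periods
\[
\int_{[0,1]^3}\frac{dx\,dy\,dz}{1-xyz}\qquad\text{and}\qquad
\int_{[0,1]^2}\frac{dx\,dy}{1+x^2y^2}.
\]
They can therefore be computed within the bound of Brent and Salamin for $\pi$.
So can every multiple zeta value.

\no
{\bf Example 3.} For positive integers $a$ and $b$, Euler's beta integral gives
\[
\Gamma(a/b)^b=(a-1)!\,\prod_{j=1}^{b-1}\int_0^1x^{a/b-1}(1-x)^{ja/b-1}dx.
\]
A $b$-th root costs $O(M(N))$. So the bound \eqref{agm}, which the
arithmetic-geometric mean gives when $b$ divides $24$, holds for every $b$.

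\no
{\bf Example 4.} Theorem \ref{coef} computes the Ap\'ery number
$\sum_k\binom Nk^2\binom{N+k}k^2$ exactly in time \eqref{agm}. The same is true
of the $N$-th coefficient of any algebraic series over $\Qb$, and of any diagonal
of a rational function over $\Qb$.

\no
{\bf Note.} The arithmetic-geometric mean also accepts arguments given to $N$
bits, whereas our theorems concern a fixed integral. They do not cover Euler's
constant, which is not known to be a value of a $G$-function. The constants $B$
and $K$ in the proof are very large, and we make no claim about practical running
times.

\end{document}
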